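\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{{\sc Time-Homogeneous Diffusions with Given Marginals in Any Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu,\nu$ be integrable laws on $\R^d$ and let $T$ be a positive random time with finite mean, for instance $T=1$. We prove that there is a time-homogeneous, elliptic, generalised martingale diffusion, independent of $T$, with initial law $\mu$ and law $\nu$ at time $T$, if and only if $(\mu,\nu)$ is an irreducible pair in convex order. No regularity of the measures is assumed. In particular, every integrable law on $\R^d$ is reached from its mean at time one. If $\nu$ has convex support the paths are continuous, even when $\nu$ is purely atomic. If $\nu$ has a positive density the process solves $\mathrm{d}X_t=\sigma(X_t)\dd W_t$.
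\end{abstract}

\section{Introduction}

Take two probability measures $\mu,\nu$ on $\R^d$ and a time $T$, fixed or random. When is there a time-homogeneous martingale diffusion $(X_t)$, independent of $T$, which starts with law $\mu$ and has law $\nu$ at time $T$? For regular measures this asks for a matrix function $\sigma$, not depending on time, such that
\begin{equation}\label{eq:sde}
X_t=X_0+\int_0^t\sigma(X_s)\dd W_s,\qquad X_0\sim\mu,\quad X_T\sim\nu .
\end{equation}
For general measures one has to allow singular time changes, described by a speed measure.

On the line every martingale diffusion is a time change of Brownian motion, so only the speed measure has to be found. For $d\ge2$ Brownian motion cannot play this role. It does not hit points, and its stopping distributions are constrained by all subharmonic functions, not only by the convex ones. The diffusion to be time-changed must itself be built from $\mu$ and $\nu$.

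We solve the problem in every dimension. Theorem~\ref{thm:main} states that an elliptic solution exists exactly when $(\mu,\nu)$ is irreducible, in the sense used in martingale transport. This condition always holds if $\mu$ is the point mass at the mean of $\nu$. The target may have atoms, singular parts, and mass on the boundary of its convex hull.

The processes are defined in Section~\ref{sec:def}. In Section~\ref{sec:main} we state the theorem and carry out the central construction, an elliptic solution $S$ of $\frac12\dv\dv S=\nu-\mu$ whose diffusion can hit every set charged by $\mu$ or $\nu$. The idea is that divergence-free fields may be added to $S$ without changing the equation, and that a suitably singular one makes the diffusion hit a point. In Section~\ref{sec:analytic} we prove estimates which do not depend on the speed measure, and deduce that for a standard exponential time the speed measure can be taken to be the interior part of $\nu$. In Section~\ref{sec:general} we treat general $T$ by a fixed point argument and a passage to the limit.

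\subsection{Motivation and earlier work}

For $d=1$ and a deterministic starting point the question was posed by \citet{CHO}, whose principal interest was a fixed time. They gave an explicit solution for exponential $T$ and related it to the embedding of \citet{BLJ}. The fixed time problem on the line was solved by \citet{EHJT} and by \citet{Noble13}. See also the earlier embedding by additive functionals of \citet{Monroe}, and \citet{Noble15} for drift and killing. All of these constructions use local times at points. \citet{DGPR} do without local times for L\'evy processes, but they need regular densities and their clock depends on time.

In higher dimensions, \citet{Strassen} showed that two laws are joined by some martingale if and only if they are in convex order. Markov martingale diffusions with given marginals were constructed by \citet{PRS}, after a Gaussian regularisation, and by \citet{BBST}, who proved that square integrable laws are joined by a Bass martingale if and only if they form an irreducible pair. Both constructions are time-inhomogeneous, and our theorem is the time-homogeneous counterpart of the second. \citet{BZ} embed centred planar laws in Walsh Brownian motion, which moves only along rays. Irreducibility in $\R^d$ was analysed by \citet{DMT} and \citet{OS}.

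In finance, $\nu$ is the joint law of $d$ assets implied by the prices of basket options with maturity $T$. Our result gives a time-homogeneous model which matches all these prices. Since the initial law is general, solutions can be concatenated to fit several maturities, as \citet{CN} do for one asset with a gamma clock. We are concerned with existence only. We make no claim about uniqueness, or about smoothness of $\sigma$.

\section{Generalised diffusions in several dimensions}\label{sec:def}

Let $D\subset\R^d$ be non-empty, open and convex. Let $S$ be a Borel field of symmetric positive definite matrices on $D$ such that $S$ and its distributional divergence $b=\dv S$ are locally integrable. Let $\rho$ be a Radon measure on $D$. Write $S:M=\tr(SM)$ and $\cE(u)=\int_D\nabla u\cdot S\nabla u\dd x$. We call $(S,\rho)$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] for each compact $K\subset D$ there is $c>0$ with $S\ge c(1+\tr S)I$ a.e.\ on $K$;
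\item[(A2)] $(\tr S+b\cdot S^{-1}b)\dd x\le\rho$;
\item[(A3)] for each compact $K\subset D$ and $\epsilon>0$ there are a compact $K'\subset D$ and $C<\infty$ such that
\[
\int_Ku^2\dd\rho\le\epsilon\,\cE(u)+C\int_{K'}u^2\dd x,\qquad u\in C_c^\infty(D).
\]
\end{itemize}
By (A1), the matrix $S/\tr S$ is locally uniformly elliptic.

Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2=L^2(D,\rho)$. Let $\cH$ be the completion of $C_c^\infty(D)$ for the norm $\|u\|_\cH^2=\cE(u)+\|u\|^2$. By (A1) and (A2), convergence in $\cH$ implies convergence in $H^1_{\rm loc}(D)$. Hence $\cH$ is a subspace of $L^2$, and it is stable under the usual truncations. The inequality in (A3) extends to $\cH$. Together with Rellich's theorem and the ordinary Poincar\'e inequality it gives, for every compact $K\subset D$:
\begin{itemize}
\item[(H1)] an element of $\cH$ which vanishes Lebesgue-a.e.\ is zero;
\item[(H2)] bounded subsets of $\cH$ are relatively compact in $L^2(K,\rho)$;
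\item[(H3)] $\|u\|_\cH^2\le C_K\big(\cE(u)+\|u\one_{D\setminus K}\|^2\big)$ for $u\in\cH$.
\end{itemize}

Define the bounded Borel matrix field $\alpha$ by $\alpha\rho=S\dd x$, and put $Lu=\frac12\alpha:\nabla^2u$. The form
\[
\fa(u,v)=\frac12\int\nabla u\cdot S\nabla v\dd x+\frac12\int(b\cdot\nabla u)v\dd x
\]
satisfies $\fa(u,v)=-(Lu,v)$ for $u\in C_c^\infty(D)$. By (A2), $|\int(b\cdot\nabla u)v\dd x|\le\cE(u)^{1/2}\|v\|$. Thus $\fa$ is bounded on $\cH$ and
\begin{equation}\label{eq:coercive}
\fa(u,u)+\|u\|^2\ge\tfrac14\|u\|_\cH^2 .
\end{equation}
Also $\fa(\hat u,u-\hat u)=0$ for $\hat u=(0\vee u)\wedge1$. So $(\fa,\cH)$ is a regular lower bounded semi-Dirichlet form. By \citet[Section~4]{FU}, such a form has an associated Hunt process $(Y_s,\Prob^x)$, defined outside a $\rho$-null Borel set of starting points. Its resolvent $R_\lambda$ gives quasi-continuous versions of the resolvent of $\fa$, and the excluded set can be enlarged to contain any given set of zero capacity. Let $\zeta$ be the lifetime of $Y$.

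For $\varphi\in C_c^\infty(D)$ we have $R_2(2\varphi-L\varphi)=\varphi$ quasi-everywhere. Using a countable dense family, we may therefore assume that $\varphi(Y_s)-\int_0^sL\varphi(Y_r)\dd r$ is a martingale for all such $\varphi$. Applying this to $\varphi,\dots,\varphi^4$ gives $\E^x|\varphi(Y_s)-\varphi(Y_r)|^4\le C|s-r|^2$, so $\varphi(Y)$ is continuous. Consequently $Y$ is a continuous local martingale on $[0,\zeta)$ with
\[
\mathrm{d}\langle Y\rangle_s=\alpha(Y_s)\dd s ,
\]
and on $\{\zeta<\infty\}$ it eventually leaves each compact subset of $D$. We let $Y_\zeta=\lim_{s\uparrow\zeta}Y_s$ when this limit exists in $\partial D$. Otherwise $Y_\zeta$ is a cemetery state.

A \emph{speed measure} is a measure $m=g\rho$ with $g:D\to[0,\infty)$ Borel. Put
\begin{equation}\label{eq:X}
\Phi_s=\int_0^sg(Y_r)\dd r,\qquad A_t=\inf\{s<\zeta:\Phi_s>t\}\wedge\zeta,\qquad X_t=Y_{A_t},
\end{equation}
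and $X_{0-}=Y_0$. Being the time change of $Y$ by an additive functional, $X$ is a time-homogeneous strong Markov process, absorbed on $\partial D$. We call it the \emph{generalised diffusion} on $D$ with coefficient $S$ and speed measure $m$. When we say that it is started from $\mu$, we mean that $Y_0\sim\mu$, that $\mu\ll\rho$, and that a.s.\ $\Phi_s<\infty$ for all $s<\zeta$.

Three cases illustrate the definition. If $d=1$, then $X$ is the classical gap diffusion on natural scale, with speed measure $m(\mathrm{d}x)/S(x)$ in the normalisation of \citet{CHO}.

If $m=w(x)\dd x$ with $0<w<\infty$, then $\alpha=gS/w$ holds $\rho$-a.e. Changing variables in $\langle Y\rangle$ gives, up to absorption,
\begin{equation}\label{eq:sigma}
\langle Y\rangle_{A_t}=\int_0^t\sigma(X_r)^2\dd r,\qquad \sigma=(S/w)^{1/2}.
\end{equation}

Finally, let $d\ge2$ and $1<\gamma<2$, and suppose that near the origin
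\begin{equation}\label{eq:GS}
S(x)=|x|^{\gamma-d}\Big(e\otimes e+\frac{\gamma-1}{d-1}(I-e\otimes e)\Big),\qquad e=x/|x|.
\end{equation}
Operators of this kind go back to \citet{GS}. Near the origin $|Y|$ is a time-changed Bessel process of dimension $\gamma$. So $Y$ hits the origin although $S/\tr S$ is uniformly elliptic, and $m$ may have an atom there. What matters for us is that the field \eqref{eq:GS} is also divergence free.

\section{Main result and construction of the coefficient}\label{sec:main}

Let $\mu,\nu$ be probability measures on $\R^d$ with finite first moments, and let $D$ be the interior of the convex hull of $\supp\nu$. We exclude the trivial case in which $\nu$ is a point mass. Passing to the affine hull of $\supp\nu$, we may then assume $D\ne\emptyset$.

A martingale coupling is a law $\mu(\mathrm{d}x)\pi_x(\mathrm{d}y)$ with second marginal $\nu$ such that $\pi_x$ has mean $x$. Following \citet{DMT}, we call $(\mu,\nu)$ \emph{irreducible} if there is a martingale coupling for which the closed convex hull of $\supp\pi_x$ is $\overline D$ for $\mu$-a.e.\ $x$. This implies $\mu(D)=1$.

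\begin{theorem}\label{thm:main}
Let $T$ be a random variable in $(0,\infty)$ with $\E T<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] The pair $(\mu,\nu)$ is irreducible.
\item[(ii)] There is a generalised diffusion $X$ on $D$, started from $\mu$ and independent of $T$, such that $X_T\sim\nu$ and $(Y_{s\wedge A_T})_{s\ge0}$, and hence $(X_{t\wedge T})_{t\ge0-}$, is a uniformly integrable martingale.
\end{itemize}
When they hold, $(S,\rho)$ can be chosen independently of $T$, and in addition:
\begin{itemize}
\item[(a)] the speed measure $m$ is finite and equivalent to $\nu|_D$;
\item[(b)] if $\supp\nu$ is convex, then a.s.\ $X_0=X_{0-}$ and $X$ is continuous on $[0,T]$;
\item[(c)] if $T$ is exponential with mean $1$, then $m=\nu|_D$.
\end{itemize}
\end{theorem}

Throughout, $T$ is independent of $Y$ and is included in the initial $\sigma$-field.

\begin{corollary}\label{cor}
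Every integrable law on $\R^d$ is the law at time $1$ of a generalised martingale diffusion started at its mean. If $(\mu,\nu)$ is irreducible and $\nu|_D$ is equivalent to Lebesgue measure on $D$, then there is a Borel matrix function $\sigma$, positive definite on $D$ and zero on $\partial D$, for which \eqref{eq:sde} has a weak solution on $[0,T]$ that is a martingale and a time-homogeneous strong Markov process.
\end{corollary}

The first statement holds because $(\delta_{x_0},\nu)$ is irreducible when $x_0$ is the mean of $\nu$. The second follows from (a), (b), \eqref{eq:sigma} and the representation of continuous martingales as stochastic integrals. At the other extreme, let $\nu$ be carried by $\mathbb{Q}^d$ and charge each of its points. Then we obtain a continuous strong Markov martingale which is at a rational point at almost every time, and which has law $\nu$ at time $1$.

\begin{remark}
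Convex order alone would not give (b), even if ellipticity were dropped. Let $\mathcal U$ be the uniform law on $[-1,1]$, and take
\[
\mu=\tfrac12\delta_{(0,0)}+\tfrac12\delta_0\otimes\mathcal U,\qquad
\nu=\tfrac14\delta_{(-1,0)}+\tfrac14\delta_{(1,0)}+\tfrac12\,\mathcal U\otimes\mathcal U .
\]
These laws are in convex order and $\supp\nu$ is a square. The second coordinate of any martingale joining them is constant, so from the origin the first coordinate must be absorbed at $\pm1$ by time $1$. A continuous time-homogeneous strong Markov martingale cannot do this. For some $\epsilon>0$ it would have positive probability of going to $1/2$ and back to $0$ in a time exceeding $\epsilon$, and therefore of doing so more than $1/\epsilon$ times in a row.
\end{remark}

The proof of Theorem~\ref{thm:main} occupies the rest of the paper. We begin with the coefficient.

\begin{proposition}\label{prop:S}
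If $(\mu,\nu)$ is irreducible, there is an admissible pair $(S,\rho)$ on $D$ with $\mu+\nu|_D\le\rho$ and
\begin{equation}\label{eq:divdiv}
\frac12\int_DS:\nabla^2f\dd x=\int f\dd(\nu-\mu)
\end{equation}
for every smooth, convex, Lipschitz $f:\R^d\to\R$. If $\supp\nu$ is convex, it can be chosen so that every element of $\cH$ which vanishes $\nu$-a.e.\ on $D$ is zero.
\end{proposition}

\begin{proof}
Cover $D$ by open balls $B_j$ of radii $r_j\le1$ such that the closures of the concentric balls $4B_j$ lie in $D$ and form a locally finite family there. Let $\chi_j\in C_c^\infty(B_j)$ be a partition of unity on $D$. Let $\psi_j\in C_c^\infty(4B_j)$ be non-negative and equal to $1$ on $3B_j$.

\smallskip
\emph{Step 1: room in the convex order.} We claim that there are constants $C_j$ such that
\begin{equation}\label{eq:room}
\int f\Delta\psi_j\dd x\le C_j\int f\dd(\nu-\mu)
\end{equation}
for all convex Lipschitz $f$. The argument is a compactness argument of a kind familiar in martingale transport; compare \citet{BBST}.

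If the claim fails, there are such functions $f_n$ with $\int f_n\Delta\psi_j\dd x=1$ and $\int f_n\dd(\nu-\mu)\to0$. Take $\pi$ as in the definition of irreducibility. The non-negative functions $x\mapsto\int f_n\dd\pi_x-f_n(x)$ tend to zero in $L^1(\mu)$. Along a subsequence they tend to zero at some $x$ for which $\pi_x$ has mean $x$ and its support has closed convex hull $\overline D$. Subtracting supporting affine functions at $x$, we may assume $f_n\ge0=f_n(x)$. Along a further subsequence $f_n\to0$ $\pi_x$-a.e. The set on which $f_n\to0$ is convex and has full $\pi_x$-measure, so it contains $D$. By convexity the convergence is locally uniform on $D$, which contradicts $\int f_n\Delta\psi_j\dd x=1$.

Choose $c_j>0$ with $\sum c_jC_j\le2$ and $\sum c_j\int(1+|x|)|\Delta\psi_j|\dd x<\infty$. Define the signed measure $\xi=\frac12\sum c_j\Delta\psi_j\dd x$. By \eqref{eq:room}, the finite measures $\mu'=\mu+\xi^+$ and $\nu'=\nu+\xi^-$ are in convex order. By the theorem of \citet{Strassen} they have a martingale coupling $\pi'$. It is carried by $D\times\overline D$.

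\smallskip
\emph{Step 2: localisation.} A martingale coupling gives a positive semidefinite matrix measure by integration along segments, as in \citet{BB}. We need a localised version. Write $z_t=x+t(y-x)$ and put
\[
M_j=2\iint_0^1(1-t)\chi_j(z_t)\,(y-x)\otimes(y-x)\,\delta_{z_t}\dd t\,\pi'(\mathrm{d}x,\mathrm{d}y).
\]
The set of $t$ with $z_t\in B_j$ has length at most $2r_j/|y-x|$, so $M_j$ is finite. Since $z_t\in D$ for $t<1$, Taylor's formula and the martingale property give
\begin{equation}\label{eq:sumM}
\frac12\sum_j\int\nabla^2f:\mathrm{d}M_j=\int f\dd(\nu'-\mu')=\int f\dd(\nu-\mu-\xi)
\end{equation}
for smooth convex Lipschitz $f$.

Now let $f$ be any smooth function, put $\phi(t)=(1-t)\chi_j(z_t)$, and integrate by parts twice in $t$. The boundary terms which are linear in $y-x$ have $\pi'$-integral zero. This leaves
\[
\frac12\int\nabla^2f:\mathrm{d}M_j=\int\Big[(\chi_jf)(y)-(\chi_jf)(x)+\int_0^1\phi''(t)f(z_t)\dd t\Big]\dd\pi'.
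\]
By the same bound on lengths, $\int_0^1|\phi''|\dd t\le C(1+|y-x|)$. The right-hand side is therefore $\int f\dd\theta_j$ for a finite signed measure $\theta_j$ on $B_j$.

\smallskip
\emph{Step 3: definition of $S$.} Suppose first that $\supp\nu$ is convex, and so equal to $\overline D$. For $l\ge1$ put $h=2^{-l}r_j$, partition $\R^d$ into cubes $Q$ of diameter $h$, and let
\[
\lambda_{j,l}=\sum_{Q\cap B_j\ne\emptyset}h^d\,\frac{\nu|_Q}{\nu(Q)}.
\]
The total mass of $\lambda_{j,l}$ is bounded in $l$. If $\supp\nu$ is not convex, let $\lambda_{j,l}=0$. In both cases
\[
\Lambda_j=|\theta_j|+\chi_j(\mu+\nu)+\sum_{l\ge1}l^{-2}\lambda_{j,l}
\]
is a finite measure on $2B_j$.

Put $\gamma=3/2$ if $d\ge2$ and $\gamma=1$ if $d=1$, and let $k_j(x)=|x|^{\gamma-d}\one_{\{|x|<r_j\}}$. We use two kernels.

The first is a symmetric matrix field $Z_j$ such that, for some constant $C_j'$,
\begin{equation}\label{eq:Z}
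\dv Z_j=0,\qquad |Z_j|\le C'_jk_j,\qquad Z_j\ge\big(k_j-C'_j\one_{\{|x|<r_j\}}\big)I .
\end{equation}
For $d=1$ take $Z_j=0$. For $d\ge2$, with $r=|x|$ and $e=x/r$, take
\[
Z_j=P(r)\,e\otimes e+\Big(P(r)+\frac{rP'(r)}{d-1}\Big)(I-e\otimes e),
\]
where $P$ is smooth on $(0,\infty)$, equals $2(d-1)r^{\gamma-d}$ near $0$, and vanishes for $r\ge r_j/2$. The divergence of a radial field $P\,e\otimes e+\tilde P(I-e\otimes e)$ is $(P'+(d-1)(P-\tilde P)/r)e$, which is zero here. As $\gamma>1$ we have $Z_j\in W^{1,1}(\R^d)$, so there is no contribution from the origin. Near the origin the eigenvalues of $Z_j$ are $2(d-1)k_j$ and $k_j$, and \eqref{eq:Z} follows.

For the second kernel, let $\eta_s(x)=s^{-d}\eta(x/s)$ be a radial mollifier supported in $\{|x|\le s\}$, and let $\Gamma$ be the radial fundamental solution of $\frac12\Delta\Gamma=\delta_0$. Put $J_s=\Gamma-\Gamma*\eta_s$. By the mean value property $J_s$ vanishes for $|x|>s$, and $J_s(x)=s^{2-d}J_1(x/s)$. Hence
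\begin{equation}\label{eq:J}
\tfrac12\Delta J_s=\delta_0-\eta_s,\qquad |J_s|\le Cs^{2-\gamma}|x|^{\gamma-d},\qquad|\nabla J_s|\le C|x|^{1-d}.
\end{equation}

Choose $\epsilon_j>0$ with $\epsilon_jC_j'\Lambda_j(\R^d)\le c_j/2$. Then, using $\gamma<2$, choose $s_j<r_j$ with $|J_{s_j}|\le\epsilon_jk_j/2$. Define
\begin{equation}\label{eq:Sdef}
S_j=c_j\psi_jI+M_j*\eta_{s_j}+(\theta_j*J_{s_j})I+\epsilon_j\Lambda_j*Z_j,\qquad S=\sum_jS_j .
\end{equation}
The third term corrects the error made by smoothing $M_j$. It has no sign, but it is dominated by the singular part of the fourth term, whose bounded negative part is in turn dominated by the first. Precisely, $S_j$ vanishes outside $4B_j$ and
\begin{equation}\label{eq:Sbounds}
\tfrac12\big(c_j\psi_j+\epsilon_j\Lambda_j*k_j\big)I\le S_j\le C_j''\big(1+\Lambda_j*k_j\big)I .
\end{equation}
The sum defining $S$ is locally finite, so (A1) holds. By \eqref{eq:Z} and \eqref{eq:J}, for smooth $f$,
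\[
\frac12\int S_j:\nabla^2f\dd x=\frac{c_j}2\int f\Delta\psi_j\dd x+\int f\dd\theta_j .
\]
If $f$ is also convex and Lipschitz, we can sum over $j$ by monotone convergence, and \eqref{eq:sumM} gives \eqref{eq:divdiv}.

\smallskip
\emph{Step 4: the measure $\rho$.} The field $b=\dv S$ differs from $\sum\theta_j*\nabla J_{s_j}$ by a smooth field. Put $\tilde k_j=|x|^{2-\gamma-d}\one_{\{|x|<r_j\}}$, which is integrable. By \eqref{eq:J} and Cauchy--Schwarz,
\[
|\theta_j*\nabla J_{s_j}|^2\le C(\Lambda_j*k_j)(\Lambda_j*\tilde k_j).
\]
Define
\[
\rho=\mu+\nu|_D+(\tr S+b\cdot S^{-1}b)\dd x,
\]
so that (A2) holds. By \eqref{eq:Sbounds}, on each compact set $\rho$ is bounded by a multiple of Lebesgue measure plus multiples of finitely many of the measures $\Lambda_j*\omega_j$, where $\omega_j=\delta_0+(k_j+\tilde k_j)\dd x$. Thus $\rho$ is a Radon measure, and it is enough to prove the inequality in (A3) for $\Lambda_j*\omega_j$.

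Fix $j$ and $u\in C_c^\infty(D)$. For $z\in2B_j$ and a unit vector $e$ put
\[
V(z,e)=\int_0^{r_j}|\nabla u(z+se)|^2s^{\gamma-1}\dd s .
\]
In polar coordinates, \eqref{eq:Sbounds} gives
\begin{equation}\label{eq:V}
\iint V(z,e)\dd e\,\Lambda_j(\mathrm{d}z)=\int|\nabla u|^2\,(\Lambda_j*k_j)\dd x\le2\epsilon_j^{-1}\cE(u).
\end{equation}
By Cauchy--Schwarz along the ray, for $t,t'\in[0,r_j]$,
\begin{equation}\label{eq:ray}
|u(z+te)-u(z+t'e)|^2\le2|t-t'|^{2-\gamma}V(z,e).
\end{equation}
Let $0<h<r_j/2$. Average over $t'$ in an interval of length $h$ contained in $[h,r_j]\cap[t-2h,t+2h]$. We obtain
\[
u(z+te)^2\le Ch^{2-\gamma}V(z,e)+2h^{-d}\int_0^{r_j}u(z+se)^2s^{d-1}\dd s .
\]
The right-hand side does not depend on $t$, and $\omega_j$ is finite and rotation invariant. Integrating, and using \eqref{eq:V},
\[
\int u^2\dd(\Lambda_j*\omega_j)\le Ch^{2-\gamma}\cE(u)+Ch^{-d}\int_{3B_j}u^2\dd x,
\]
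with $C$ independent of $h$ and $u$. This proves (A3).

\smallskip
\emph{Step 5: convex support.} Let $h=2^{-l}r_j$. Taking $t'=0$ and $t\le h$ in \eqref{eq:ray} gives
\[
h^{-d}\int_{|x-z|\le h}u^2\dd x\le Cu(z)^2+Ch^{2-\gamma}\int V(z,e)\dd e .
\]
Integrate against $\lambda_{j,l}\le l^2\Lambda_j$. Every closed ball of radius $h$ centred in $B_j$ has $\lambda_{j,l}$-mass at least $h^d$, so
\[
\int_{B_j}u^2\dd x\le C\int u^2\dd\lambda_{j,l}+Cl^2h^{2-\gamma}\cE(u),
\]
with $C$ independent of $l$. This extends to $u\in\cH$, because $\lambda_{j,l}$ is bounded by a multiple of $\nu|_D$. If $u=0$ $\nu$-a.e., let $l\to\infty$. Then $u=0$ Lebesgue-a.e., and $u=0$ by (H1).
\end{proof}

\section{Analytic estimates and the exponential time}\label{sec:analytic}

The first two lemmas of this section hold for any admissible pair. We localise by killing. For a compact, possibly empty, set $K\subset D$ let
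\[
\kappa=\kappa_K=\inf\Big\{s<\zeta:\int_0^s\one_{D\setminus K}(Y_r)\dd r>\mathbf e\Big\}\wedge\zeta ,
\]
where $\mathbf e$ is a standard exponential variable, independent of $(Y,T)$ and the same for all $K$. By the Feynman--Kac formula, the process killed at $\kappa$ is associated with
\[
\fa_K(u,v)=\fa(u,v)+(\one_{D\setminus K}u,v).
\]
We identify a form with the operator $u\mapsto\fa_K(u,\cdot)$ from $\cH$ to its dual $\cH^*$, and extend everything bilinearly to complex functions. If $g\ge0$ is bounded and $\operatorname{Re}\lambda\ge0$, then
\[
\fa_K+\lambda g=(\fa+1+\lambda g)-\one_K .
\]
By \eqref{eq:coercive} and (H2) this is a compact perturbation of an isomorphism. It is therefore injective if and only if it is surjective.

\begin{lemma}\label{lem:green}
The operator $\fa_K$ is invertible. For $f\in L^2$ the function $Gf(x)=\E^x\int_0^\kappa f(Y_s)\dd s$ is a version of $\fa_K^{-1}f$.
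\end{lemma}

\begin{proof}
We adapt the proof of the weak maximum principle in \citet[Theorem~8.1]{GT}. Let $\lambda\ge0$ and let $u\in\cH$ be real with $(\fa_K+\lambda)u=0$. Suppose that its Lebesgue essential supremum $M$ is positive, possibly infinite. For $0<l<M$ put $v=(u-l)^+\ne0$ and $E_l=\{l<u<M\}$. Since $\nabla v=0$ a.e.\ outside $E_l$, testing with $v$ gives
\[
0\ge\tfrac12\cE(v)-\tfrac12\cE(v)^{1/2}\|v\one_{E_l}\|+\|v\one_{D\setminus K}\|^2 .
\]
Hence $\cE(v)+3\|v\one_{D\setminus K}\|^2\le\|v\one_{K\cap E_l}\|^2$. The left side is at least $c\|v\|_\cH^2$ by (H3). As $l\uparrow M$ we have $\rho(K\cap E_l)\to0$, so the right side is $o(\|v\|_\cH^2)$ by (H2). This is a contradiction. The same argument applies to $-u$, so $u=0$ by (H1).

Thus $\fa_K+\lambda$ is invertible for all $\lambda\ge0$. For non-negative $p,f\in L^2$, the function $(p,(\fa_K+\lambda)^{-1}f)$ is analytic near $[0,\infty)$. For large $\lambda$ it is the Laplace transform of $s\mapsto\E^{p\rho}[f(Y_s);s<\kappa]$. A finite abscissa of convergence of the Laplace transform of a non-negative function is a singular point \citep[Theorem~1.5.3]{ABHN}. So the transform converges at $\lambda=0$, with value $(p,\fa_K^{-1}f)$.
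\end{proof}

The point of the next lemma is that its constants do not depend on the speed measure.

\begin{lemma}\label{lem:analytic}
Let $Y_0\sim p\rho$ with $p\in L^2$. There are $C<\infty$ and a sector $\Sigma=\{z\neq0:|\arg z|<\vartheta\}$, depending only on $(S,\rho)$, $K$ and $p$, such that the following holds for every $m=g\rho$ with $g$ bounded.
\begin{itemize}
\item[(i)] For $\operatorname{Re}\lambda\ge0$ the inverse $G_\lambda=(\fa_K+\lambda g)^{-1}$ exists and has norm at most $C$. For $f\in L^2$ we have $G_\lambda f(x)=\E^x\int_0^\kappa e^{-\lambda\Phi_s}f(Y_s)\dd s$.
\item[(ii)] There is a holomorphic map $z\mapsto U_z$ from $\Sigma$ to $\cH$, with derivative $u_z$, such that
\begin{equation}\label{eq:bounds}
\|U_z\|_\cH\le C,\qquad\|u_z\|_\cH+\int|u_z|^2\dd m\le C/|z| .
\end{equation}
For $t>0$, $f\in L^2$ and $v\in\cH$ we have $u_t\ge0$ and
\begin{gather}
(U_t,f)=\E\int_0^{A_t\wedge\kappa}f(Y_s)\dd s,\qquad \Prob(X_t\in\mathrm{d}x,\ A_t<\kappa)=u_t(x)\,m(\mathrm{d}x),\label{eq:prob}\\
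\fa_K(v,U_t)=(v,p-gu_t).\label{eq:forward}
\end{gather}
\item[(iii)] If $g_n\to g$ boundedly and $\rho$-a.e., the corresponding $U_t$ and $u_t$ converge in $\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be the expectation in (i). Then $|w|\le G|f|$, and the Markov property gives $w=G(f-\lambda gw)$. Hence $w\in\cH$ and $(\fa_K+1+\lambda g)w=f+w$. The operator on the left has an inverse of norm at most $4$, by \eqref{eq:coercive}. So $\|w\|_\cH\le C\|f\|$.

Given $F\in\cH^*$, put $w_1=(\fa_K+1+\lambda g)^{-1}F$ and let $w$ be as above with $f=w_1$. Then $(\fa_K+\lambda g)(w_1+w)=F$ and $\|w_1+w\|_\cH\le C\|F\|_{\cH^*}$. This gives surjectivity, hence invertibility, and proves (i).

The operators $\lambda gG_\lambda=\mathrm{Id}-\fa_KG_\lambda$ are uniformly bounded on $\cH^*$, and
\[
\fa_K+\lambda'g=\big(\mathrm{Id}+(\lambda'-\lambda)gG_\lambda\big)(\fa_K+\lambda g).
\]
By a Neumann series, $G_\lambda$ extends holomorphically, with a uniform bound, to a fixed sector of half-angle greater than $\pi/2$. So does its transpose $G_\lambda^\top:\cH^*\to\cH$. Put
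\[
U_z=\frac1{2\pi i}\int e^{\lambda z}\lambda^{-1}G^\top_\lambda p\dd\lambda ,
\]
where the contour consists of two rays in this sector, lying in the left half-plane, joined by an arc of radius $1/|z|$. By the inversion theorem for sectorial Laplace transforms \citep[Theorem~2.6.1]{ABHN}, $U$ is holomorphic in a sector about $(0,\infty)$ and has Laplace transform $\lambda^{-1}G_\lambda^\top p$. The integral gives $\|U_z\|_\cH\le C$, and Cauchy's estimate gives $\|u_z\|_\cH\le C/|z|$ in a smaller sector $\Sigma$.

By (i), the two sides of the first identity in \eqref{eq:prob} have the same Laplace transform. Both are right-continuous, so they agree. In particular $U_t$ increases with $t$, and $u_t\ge0$. Taking $f=g\varphi$ with $\varphi\in C_c(D)$ and changing variables, we get
\[
(U_t,g\varphi)=\int_0^t\E[\varphi(X_r);A_r<\kappa]\dd r.
\]
The integrand is right-continuous, and the second identity follows.

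Inverting the equation $\fa_K(v,G^\top_\lambda p)+\lambda(v,gG^\top_\lambda p)=(v,p)$ gives
\[
\int_0^t\fa_K(v,U_r)\dd r+(v,gU_t)=t(v,p),
\]
and hence \eqref{eq:forward}. By analytic continuation \eqref{eq:forward} holds throughout $\Sigma$. Taking for $v$ the complex conjugate of $u_z$ gives the remaining bound in \eqref{eq:bounds}.

For (iii), write $G_{n,\lambda}$ for the operator associated with $g_n$. Then
\[
G_{n,\lambda}^\top p-G_\lambda^\top p=\lambda G_{n,\lambda}^\top\big((g-g_n)G_\lambda^\top p\big)\to0\quad\text{in }\cH,
\]
and dominated convergence applies in the contour integrals for $U_t$ and $u_t$.
\end{proof}

From now on, except in the proof of necessity, $(\mu,\nu)$ is irreducible, $(S,\rho)$ is given by Proposition~\ref{prop:S}, and $Y_0\sim\mu$. Write
\[
\mu=p\rho,\qquad\nu|_D=q\rho,\qquad0\le p,q\le1 .
\]
Fix compact sets $K_n\uparrow D$, each in the interior of the next. Let $H_n$ be the exit time of $Y$ from $K_n$ and put $\kappa_n=\kappa_{K_n}$. Then $H_n\le\kappa_n\le\kappa_{n+1}$ and $H_n\uparrow\zeta$.

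The following lemma reduces the embedding of $\nu$ to two inequalities inside $D$. The behaviour at the boundary and at infinity then follows.

\begin{lemma}\label{lem:identify}
Let $\tau\le\zeta$ be a stopping time such that, for all non-negative $f\in C_c(D)$,
\[
\E\int_0^\tau f(Y_s)\dd s\le\int f\dd\rho,\qquad\E[f(Y_\tau);\tau<\zeta]\le\int f\dd\nu .
\]
Then $(Y_{s\wedge\tau})$ is a uniformly integrable martingale and $Y_\tau\sim\nu$.
\end{lemma}

\begin{proof}
The expected occupation measure up to $\tau$ is $h\rho$ with $0\le h\le1$. For smooth convex Lipschitz $f$, It\^o's formula and \eqref{eq:divdiv} give
\[
\E f(Y_{\tau\wedge H_n\wedge n})\le\int f\dd\mu+\frac12\int S:\nabla^2f\dd x=\int f\dd\nu .
\]
By mollification the resulting inequality holds for $f=(|x|-R)^+$, so the variables $Y_{\tau\wedge H_n\wedge n}$ are uniformly integrable. Hence $Y_s$ converges as $s\uparrow\tau$, and $(Y_{s\wedge\tau})$ is a uniformly integrable martingale. On $\{\tau=\zeta\}$ the limit lies in $\partial D$. For $\zeta<\infty$ this is because $Y$ leaves compact sets. For $\zeta=\infty$ it is because the time spent in each compact set is finite.

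The law $\nu'$ of $Y_\tau$ is thus carried by $\overline D$ and satisfies $\nu'\le\nu$ on $D$. Letting $n\to\infty$ in It\^o's formula,
\begin{equation}\label{eq:defect}
\int f\dd(\nu-\nu')=\frac12\int(1-h)S:\nabla^2f\dd x .
\end{equation}
If $D=\R^d$, then $\nu'\le\nu$ already gives $\nu'=\nu$.

Otherwise let $\ell$ be the infimum of all affine functions with unit gradient which are positive on $D$. It is concave and Lipschitz on $\R^d$, and on $\overline D$ it is the distance to $\partial D$. Let $F(t)=\sqrt{1+t^2}-t-1$. This function is decreasing and Lipschitz, with $F''>0$ and $F(0)=0$. With $\ell_s=\ell*\eta_s$, the function $f=F(\ell_s)$ satisfies $\nabla^2f\ge F''(\ell_s)\nabla\ell_s\otimes\nabla\ell_s$. Insert it in \eqref{eq:defect} and let $s\to0$. By Fatou's lemma,
\[
\frac12\int(1-h)F''(\ell)\,\nabla\ell\cdot S\nabla\ell\dd x\le\int_DF(\ell)\dd(\nu-\nu')\le0 .
\]
Since $|\nabla\ell|=1$ a.e., we get $h=1$ Lebesgue-a.e. So both sides of \eqref{eq:defect} vanish for all smooth convex Lipschitz $f$. Every function in $C_c^\infty(\R^d)$ is a difference of two such functions, and therefore $\nu'=\nu$.
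\end{proof}

To verify the two inequalities we use a comparison principle.

\begin{lemma}\label{lem:compare}
Let $U\in\cH$ and $f,e\in L^2$. Suppose that $\fa_K(v,U)=(v,p-f)$ for all $v\in\cH$, and that $f\ge q\one_KU-e$ on $\{U>1\}$. Then $\|(U-1)^+\|\le C_K\|e\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:divdiv}, $\frac12\int b\cdot\nabla\varphi\dd x=(\varphi,p-q)$ for $\varphi\in C_c^\infty(D)$, and hence for Lipschitz $\varphi$ with compact support in $D$. Put $v=(U-1)^+$. If $U\in C_c^\infty(D)$, the choices $\varphi=v^2$ and $\varphi=v$ give
\[
\int(b\cdot\nabla v)v\dd x=(v^2,p-q),\qquad\frac12\int(b\cdot\nabla v)(U\wedge1)\dd x=(v,p-q).
\]
These identities extend to $U\in\cH$: under approximation of $U$, the truncations converge strongly in $L^2$ and weakly in $\cH$. Testing the equation with $v$, and writing $U=v+U\wedge1$, we find
\[
\tfrac12\cE(v)+\tfrac12(v^2,p-q)-(v,q)+\big(v+v^2,\ \one_{D\setminus K}+q\one_K\big)\le(v,e).
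\]
Since $p\ge0$ and $0\le q\le1$, the left side is at least $\frac12\cE(v)+\frac12\|v\one_{D\setminus K}\|^2$. Now use (H3).
\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(ii) and (c) in Theorem~\ref{thm:main} for standard exponential $T$]
Take $g=q\one_K$ in Lemma~\ref{lem:analytic}(i) and put $U=G_1^\top p$. Lemma~\ref{lem:compare} applies with $e=0$, so $U\le1$. In other words,
\begin{equation}\label{eq:exp}
\E\int_0^\zeta\exp\Big(-\int_0^s(q\one_K+\one_{D\setminus K})(Y_r)\dd r\Big)f(Y_s)\dd s\le\int f\dd\rho,\qquad f\ge0 .
\end{equation}
Now take $m=\nu|_D$, that is $g=q$. Letting $K\uparrow D$ in \eqref{eq:exp},
\[
\E\int_0^{A_T}f(Y_s)\dd s=\E\int_0^\zeta e^{-\Phi_s}f(Y_s)\dd s\le\int f\dd\rho .
\]
Applying this to $qf$,
\[
\E[f(Y_{A_T});A_T<\zeta]=\E\int_0^\zeta e^{-\Phi_s}(qf)(Y_s)\dd s\le\int_D f\dd\nu .
\]
Lemma~\ref{lem:identify} completes the proof.
\end{proof}

For $d=1$, equation \eqref{eq:divdiv} forces $S(x)=\int|x-y|\,(\nu-\mu)(\mathrm{d}y)$. The classical speed measure is $\nu(\mathrm{d}x)/S(x)$, and for $\mu=\delta_{x_0}$ this is the formula of \citet{CHO}.

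\section{Fixed and general times}\label{sec:general}

For general $T$ we construct approximate solutions and pass to the limit. The danger is that the approximate speed measures concentrate on smaller and smaller sets, which delay the process but are not seen in its law at time $T$. The next lemma excludes this. It is a uniform version of the principle that a matrix entry of a positive holomorphic semigroup is either always positive or always zero; see \citet{KR}. Its proof is given at the end of the section.

\begin{lemma}\label{lem:traps}
Let $K\subset D$ be compact, $0<t_1<t_2$ and $\epsilon>0$. There is $C<\infty$ such that, for all $m=g\rho$ with $g$ bounded and integrable, all Borel $E\subset D$ and all $t,t'\in[t_1,t_2]$,
\[
\Prob(X_t\in E,\ A_t<\kappa_K)\le\epsilon\,m(D)^{1/2}+C\,\Prob(X_{t'}\in E,\ A_{t'}<\kappa_K).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
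Part~I proves that (i) implies (ii), Part~II proves (a) and (b), and Part~III proves that (ii) implies (i).

\smallskip
\emph{Part I: Step 1. Approximate solutions.} Fix $n$ and put $K=K_n$ and $T_n=T\vee n^{-1}$. For bounded $g$ define, with the notation of Lemma~\ref{lem:analytic},
\[
U^g=\E\,U_{T_n},\qquad u^g=\E\,u_{T_n}.
\]
These functions are non-negative, and bounded in $\cH$ uniformly in $g$. Let $\beta(r)=\min\{r,(2r-1)^+\}$ for $r\ge0$. For $N\ge1$ consider the map
\[
g\longmapsto\min\Big\{N,\ \frac{q\one_K\,\beta(U^g)}{u^g+1/N}\Big\}
\]
of the closed convex set $\{g\in L^2:0\le g\le N\one_K\}$ into itself. It is continuous by Lemma~\ref{lem:analytic}(iii), and its range is relatively compact by (H2). By Schauder's theorem it has a fixed point $g$.

This $g$ vanishes where $q=0$ and where $U^g\le1/2$. Hence, by \eqref{eq:prob},
\begin{equation}\label{eq:mass}
\int g\dd\rho\le2(U^g,g)\le2\E T_n\le C_T:=2\E T+2 .
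\end{equation}
Put $e=q\one_K\beta(U^g)-gu^g\ge0$. On $\{g<N\}$ we have $e=g/N$. On $\{g=N\}\subset K$ we have $e\le U^g$. Therefore
\[
\|e\|^2\le\frac{C_T}N+\int_{\{g=N\}}(U^g)^2\dd\rho .
\]
As $\rho(g=N)\le C_T/N$, (H2) shows that $\|e\|\to0$ as $N\to\infty$. By \eqref{eq:forward}, Lemma~\ref{lem:compare} applies to $U^g$ with $f=gu^g$. We may thus fix $N$ so large that $\|(U^g-1)^+\|\le1/n$.

Call the resulting function $g_n$, and write $\Phi^n,A^n,X^n$ for the processes in \eqref{eq:X}. They are all built from the same $Y$. Put $\tau_n=A^n_{T_n}$. Since $gu^g\le qU^g$, \eqref{eq:prob} gives, for non-negative $f\in L^2$,
\begin{align}
\E\int_0^{\tau_n\wedge\kappa_n}f(Y_s)\dd s&\le\int f\dd\rho+\|f\|/n,\label{eq:app1}\\
\E[f(Y_{\tau_n});\tau_n<\kappa_n]&\le\int_D f\dd\nu+\|f\|/n .\label{eq:app2}
\end{align}

\smallskip
\emph{Part I: Step 2. Large values of $g_n$.} Fix $k$ and $t>0$. Put $E_{n,M}=\{g_n>M\}$ and
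\[
\Theta_{n,M}=\int_0^{A^n_t\wedge\kappa_k}(g_n\one_{E_{n,M}})(Y_s)\dd s .
\]
We claim that
\begin{equation}\label{eq:ui}
\lim_{M\to\infty}\limsup_{n\to\infty}\E\,\Theta_{n,M}=0 .
\end{equation}
By a change of variables, $\E\,\Theta_{n,M}=\int_0^t\Prob(X^n_r\in E_{n,M},\,A^n_r<\kappa_k)\dd r$. Take $0<t_1<t<t_2$ with $\Prob(t_1\le T\le t_2)\ge1/2$, and let $n\ge\max\{k,1/t_1\}$. Apply Lemma~\ref{lem:traps} with $K=K_k$, and average over $t'$ with respect to the law of $T$ conditioned on $[t_1,t_2]$. For $r\in[t_1,t]$ this gives
\[
\Prob(X^n_r\in E_{n,M},\,A^n_r<\kappa_k)\le\epsilon\sqrt{C_T}+2C\,\Prob(Y_{\tau_n}\in E_{n,M},\,\tau_n<\kappa_n).
\]
By \eqref{eq:mass}, $\rho(E_{n,M})\le C_T/M$. By \eqref{eq:app2}, the last probability is then at most $C_T/M+\sqrt{C_T/M}$. So the left side of \eqref{eq:ui} is at most $t_1+t\epsilon\sqrt{C_T}$. Both $t_1$ and $\epsilon$ can be taken arbitrarily small, which proves the claim.

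\smallskip
\emph{Part I: Step 3. Convergence of the clocks.} Pass to a subsequence along which $g_n\wedge M$ converges weak$^*$ in $L^\infty(\rho)$ to some $g^{(M)}$, for every integer $M$. The functions $g^{(M)}$ increase to a function $g$ with $\int g\dd\rho\le C_T$, which vanishes where $q=0$. We take $m=g\rho$. By \eqref{eq:exp} with $K=\emptyset$ and $f=g$, almost surely $\Phi_s<\infty$ for all $s<\zeta$.

Fix $M$ and $k$, and put $f_n=(g_n\wedge M-g^{(M)})\one_{K_k}$. Then $|f_n|\le M$ and $f_n\to0$ weakly in $L^2$. For $\lambda\ge1$ it follows that $R_\lambda f_n\to0$ weakly in $\cH$, and so strongly in $L^2(K_k,\rho)$. By the Markov property and \eqref{eq:exp} with $K=\emptyset$,
\[
\E\Big(\int_0^\zeta e^{-\lambda s}f_n(Y_s)\dd s\Big)^2=2\E\int_0^\zeta e^{-2\lambda s}(f_nR_\lambda f_n)(Y_s)\dd s\le2\int|f_nR_\lambda f_n|\dd\rho\to0 .
\]
Along a further subsequence these integrals tend to zero a.s., for all positive integers $\lambda,M,k$. The functions $e^{-\lambda s}$ span a dense subspace of $L^1(0,\infty)$. Hence a.s., for all $M$ and all $s<\zeta$,
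\[
\Phi^{n,M}_s:=\int_0^s(g_n\wedge M)(Y_r)\dd r\longrightarrow\int_0^sg^{(M)}(Y_r)\dd r .
\]
The right side increases to $\Phi_s$ as $M\to\infty$. On $\{s<H_k\}$ we have
\[
0\le\Phi^n_s\wedge t-\Phi^{n,M}_s\wedge t\le\Theta_{n,M}.
\]
Since $k$ and $t$ are arbitrary, \eqref{eq:ui} shows that $\Phi^n_s\to\Phi_s$ in probability on $\{s<\zeta\}$. Along a last subsequence the convergence holds a.s.\ for all rational $s<\zeta$. By monotonicity and the continuity of $\Phi$, it then holds for all $s<\zeta$.

\smallskip
\emph{Part I: Step 4. Convergence of the stopping times.} Let $0<t_1<t_2$. By Fatou's lemma, and by \eqref{eq:bounds} and \eqref{eq:prob} for $g_n$ and $K_k$,
\[
\E\int_0^{H_k}\one_{\{t_1<\Phi_s<t_2\}}\dd s\le\liminf_n\E\int_0^{H_k}\one_{\{t_1<\Phi^n_s\le t_2\}}\dd s\le C_k\frac{t_2-t_1}{t_1}.
\]
So for each $t>0$ the interval $\{s<\zeta:\Phi_s=t\}$ a.s.\ has length zero. By independence the same is true with $T$ in place of $t$. Thus a.s.\ $\Phi_s<T$ for $s<A_T$, and $\Phi_s>T$ for $A_T<s<\zeta$.

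Since $T_n=T$ for large $n$, Step~3 gives $\tau_n\to A_T$ a.s. On $\{A_T<\zeta\}$ we also have $\tau_n<\kappa_n$ for large $n$. By Fatou's lemma, \eqref{eq:app1} and \eqref{eq:app2} yield the hypotheses of Lemma~\ref{lem:identify} for $\tau=A_T$. This proves (ii).

\smallskip
\emph{Part II.} The measure $m$ just constructed is finite, and $m\ll\nu|_D$. Let $A^{[M]}$ be the time change associated with $g\wedge M$. Then $A^{[M]}_t\downarrow A_t$ as $M\to\infty$. By \eqref{eq:bounds}, \eqref{eq:prob}, Cauchy--Schwarz and Fatou's lemma,
\[
\E[\varphi(X_t);A_t<\kappa_k]\le C_kt^{-1/2}\|\varphi\|_{L^2(m)},\qquad0\le\varphi\in C_c(D).
\]
So for every $t>0$ the law of $X_t$ on $D$ is absolutely continuous with respect to $m$. Hence $\nu|_D\ll m$, and (a) holds.

We deduce (b) from (a), so that the argument also covers the speed measure in (c). Let $\supp\nu$ be convex, and take a strictly positive $f\in L^2$. Apply Lemma~\ref{lem:analytic}(i) with $K=\emptyset$ and $g\wedge1$, and put $w_\lambda=G_\lambda f$ for $\lambda>0$. These functions are bounded in $\cH$, and hence
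\[
\lambda\int(g\wedge1)w_\lambda^2\dd\rho=(f,w_\lambda)-\fa_K(w_\lambda,w_\lambda)
\]
is bounded too. As $\lambda\to\infty$ they decrease to $w(x)=\E^x\int_0^{A_0\wedge\kappa}f(Y_s)\dd s$. Thus $w\in\cH$, and $w$ vanishes $m$-a.e., that is $\nu$-a.e.\ on $D$. By Proposition~\ref{prop:S}, $w=0$.

This means that $\Prob^x(A_0=0)=1$ for $\rho$-a.e.\ $x$. The law of $Y_s$ on $\{s<\zeta\}$ is absolutely continuous with respect to $\rho$. By the Markov property at rational times, $\Phi$ is a.s.\ strictly increasing on $[0,\zeta)$. So $A$ is continuous and $A_0=0$, which gives (b).

\smallskip
\emph{Part III.} Assume (ii), for some admissible pair and some speed measure $m=g\rho$. Let $\pi_x$ be the law of $Y_{A_T}$ under $\Prob^x$. This defines a martingale coupling of $\mu$ and $\nu$. For $\mu$-a.e.\ $x$, the process $(Y_{s\wedge A_T})$ is a uniformly integrable $\Prob^x$-martingale, so it stays in the closed convex hull of $\supp\pi_x$. Fix $t>0$ with $\Prob(T\ge t)>0$, and a ball $B$ with closure in $D$. Since countably many such balls form a base of $D$, it is enough to prove that
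\[
\E^x\int_0^{A_t}\one_B(Y_s)\dd s>0\qquad\text{for $\mu$-a.e. }x .
\]
Suppose not. Choose a bounded probability density $\tilde p$ with $\tilde p\rho\ll\mu$, carried by the set where this expectation vanishes. Take $K=\emptyset$ and consider
\[
F(r)=\E^{\tilde p\rho}\int_0^{A_r\wedge\kappa}\one_B(Y_s)\dd s,\qquad r>0 .
\]
This is the limit of the same expressions for $g\wedge M$. By Lemma~\ref{lem:analytic} they extend to uniformly bounded holomorphic functions on a fixed sector. By Vitali's theorem $F$ is analytic. It vanishes on $(0,t]$, and hence identically. As $A_r\uparrow\zeta$ when $r\to\infty$, we get $(\tilde p,G\one_B)=0$.

On the other hand, $E=\{G\one_B>0\}$ has full $\rho$-measure. Indeed $\rho(E)>0$, because $G$ is injective. The semigroup $P_s$ of $Y$ satisfies $P_sG\one_B\le e^sG\one_B$, so it leaves $L^2(E,\rho)$ invariant. The orthogonal projection onto a closed convex set invariant under the semigroup preserves the form domain \citep[Theorem~2.2]{Ouhabaz}. Hence $\one_E\varphi\in\cH$ for all $\varphi\in C_c^\infty(D)$. So $\one_E\in H^1_{\rm loc}(D)$, which forces $\one_E$ to be Lebesgue-a.e.\ constant. By (H1) it is $\rho$-a.e.\ constant. This contradicts $(\tilde p,G\one_B)=0$, and the theorem is proved.
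\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:traps}]
Put $h=t_1/2$. Let $\Omega$ be a connected open neighbourhood of $[h,t_2]$ with compact closure in the sector $\Sigma$ of Lemma~\ref{lem:analytic}. We first show that for each $\epsilon>0$ there is $C$ such that
\begin{equation}\label{eq:holo}
\int_0^h\phi(s)|F(t-s)|\dd s\le\epsilon\|F\|_{L^2(\Omega)}+C\int_0^h\phi(s)|F(t'-s)|\dd s
\end{equation}
for all holomorphic $F\in L^2(\Omega)$, all measurable $\phi:[0,h]\to[0,1]$ and all $t,t'\in[t_1,t_2]$.

If not, \eqref{eq:holo} fails with $C=n$ for some $F_n$ of norm one and some $\phi_n$, $t^{(n)}$, $t'^{(n)}$. Along a subsequence, $F_n\to F$ locally uniformly by Montel's theorem, $\phi_n\to\phi$ weak$^*$, and the two times converge to some $t$ and $t'$. The left sides of \eqref{eq:holo} are bounded, so in the limit
\[
\int_0^h\phi(s)|F(t-s)|\dd s\ge\epsilon,\qquad\int_0^h\phi(s)|F(t'-s)|\dd s=0 .
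\]
By the first relation, neither $\phi$ nor $F$ is zero. The zeros of $F$ are then isolated, which contradicts the second. This proves \eqref{eq:holo}.

The map $z\mapsto u_z$ is holomorphic with values in $L^2(m)$. Using local power series, we can choose versions such that $F_y(z)=u_z(y)$ is holomorphic on $\Omega$ for $m$-a.e.\ $y$. By \eqref{eq:bounds},
\[
\int\|F_y\|^2_{L^2(\Omega)}\,m(\mathrm{d}y)\le C_0^2,
\]
with $C_0$ independent of $m$.

Put $\phi_y(s)=\Prob^y(X_s\in E,\,A_s<\kappa)$. For $0<s<h$, the Markov property and \eqref{eq:prob} give
\[
\Prob(X_t\in E,\,A_t<\kappa)=\int F_y(t-s)\,\phi_y(s)\,m(\mathrm{d}y),
\]
and likewise for $t'$. Integrate over $s\in(0,h)$, apply \eqref{eq:holo} for each $y$, and use Cauchy--Schwarz. We obtain
\[
h\,\Prob(X_t\in E,\,A_t<\kappa)\le\epsilon\,C_0\,m(D)^{1/2}+Ch\,\Prob(X_{t'}\in E,\,A_{t'}<\kappa).
\]
Replacing $\epsilon$ by $\epsilon h/C_0$ gives the lemma.
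\end{proof}

\begin{thebibliography}{99}

\bibitem[Arendt et~al.(2011)]{ABHN}
Arendt, W., Batty, C.J.K., Hieber, M., Neubrander, F., 2011. \emph{Vector-valued Laplace Transforms and Cauchy Problems}, 2nd ed. Birkh\"auser.

\bibitem[Backhoff-Veraguas et~al.(2023)]{BBST}
Backhoff-Veraguas, J., Beiglb\"ock, M., Schachermayer, W., Tschiderer, B., 2023. Existence of Bass martingales and the martingale Benamou--Brenier problem in $\R^d$. arXiv:2306.11019.

\bibitem[Bayraktar and Zhang(2021)]{BZ}
Bayraktar, E., Zhang, X., 2021. Embedding of Walsh Brownian motion. \emph{Stochastic Process. Appl.} 134, 1--28.

\bibitem[Bertoin and Le~Jan(1992)]{BLJ}
Bertoin, J., Le~Jan, Y., 1992. Representation of measures by balayage from a regular recurrent point. \emph{Ann. Probab.} 20, 538--548.

\bibitem[Bo{\l}botowski and Bouchitt\'e(2024)]{BB}
Bo{\l}botowski, K., Bouchitt\'e, G., 2024. Kantorovich--Rubinstein duality theory for the Hessian. arXiv:2412.00516.

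\bibitem[Carr and Nadtochiy(2017)]{CN}
Carr, P., Nadtochiy, S., 2017. Local variance gamma and explicit calibration to option prices. \emph{Math. Finance} 27, 151--193.

\bibitem[Cox et~al.(2011)]{CHO}
Cox, A.M.G., Hobson, D., Ob{\l}\'oj, J., 2011. Time-homogeneous diffusions with a given marginal at a random time. \emph{ESAIM Probab. Stat.} 15, S11--S24.

\bibitem[De~March and Touzi(2019)]{DMT}
De~March, H., Touzi, N., 2019. Irreducible convex paving for decomposition of multidimensional martingale transport plans. \emph{Ann. Probab.} 47, 1726--1774.

\bibitem[D\"oring et~al.(2019)]{DGPR}
D\"oring, L., Gonon, L., Pr\"omel, D.J., Reichmann, O., 2019. On Skorokhod embeddings and Poisson equations. \emph{Ann. Appl. Probab.} 29, 2302--2337.

\bibitem[Ekstr\"om et~al.(2013)]{EHJT}
Ekstr\"om, E., Hobson, D., Janson, S., Tysk, J., 2013. Can time-homogeneous diffusions produce any distribution? \emph{Probab. Theory Related Fields} 155, 493--520.

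\bibitem[Fukushima and Uemura(2012)]{FU}
Fukushima, M., Uemura, T., 2012. Jump-type Hunt processes generated by lower bounded semi-Dirichlet forms. \emph{Ann. Probab.} 40, 858--889.

\bibitem[Gilbarg and Serrin(1956)]{GS}
Gilbarg, D., Serrin, J., 1956. On isolated singularities of solutions of second order elliptic differential equations. \emph{J. Analyse Math.} 4, 309--340.

\bibitem[Gilbarg and Trudinger(2001)]{GT}
Gilbarg, D., Trudinger, N.S., 2001. \emph{Elliptic Partial Differential Equations of Second Order}. Springer.

\bibitem[Kishimoto and Robinson(1981)]{KR}
Kishimoto, A., Robinson, D.W., 1981. Subordinate semigroups and order properties. \emph{J. Austral. Math. Soc. Ser. A} 31, 59--76.

\bibitem[Monroe(1972)]{Monroe}
Monroe, I., 1972. Using additive functionals to embed preassigned distributions in symmetric stable processes. \emph{Trans. Amer. Math. Soc.} 163, 131--146.

\bibitem[Noble(2013)]{Noble13}
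Noble, J.M., 2013. Time homogeneous diffusions with a given marginal at a deterministic time. \emph{Stochastic Process. Appl.} 123, 675--718.

\bibitem[Noble(2015)]{Noble15}
Noble, J.M., 2015. Time homogeneous diffusion with drift and killing to meet a given marginal. \emph{Stochastic Process. Appl.} 125, 1500--1540.

\bibitem[Ob{\l}\'oj and Siorpaes(2017)]{OS}
Ob{\l}\'oj, J., Siorpaes, P., 2017. Structure of martingale transports in finite dimensions. arXiv:1702.08433.

\bibitem[Ouhabaz(2005)]{Ouhabaz}
Ouhabaz, E.M., 2005. \emph{Analysis of Heat Equations on Domains}. Princeton University Press.

\bibitem[Pammer et~al.(2022)]{PRS}
Pammer, G., Robinson, B.A., Schachermayer, W., 2022. A regularized Kellerer theorem in arbitrary dimension. arXiv:2210.13847.

\bibitem[Strassen(1965)]{Strassen}
Strassen, V., 1965. The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36, 423--439.

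\end{thebibliography}

\end{document}
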